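\documentclass[a4paper]{amsart}

\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\Scal}{{\rm Scal}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\x}{\times}
\newcommand{\cjd}{\rangle}
\newcommand{\cjg}{\langle}
\newcommand{\demi}{\frac{1}{2}}
\def\qed{\hfill$\square$}

\begin{document}
\title[A Witten-Yau theorem in all degrees]{A Witten-Yau theorem in all degrees and a Lipschitz estimate for the Dirichlet problem at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X^{n+1},g)$ be a Poincar\'e-Einstein manifold and let $h$ be a metric in its conformal infinity $M$. When $\Scal_h\geq n(n-1)$, we prove that every cycle of $M$ which bounds in $\bar X$ has filling radius less than $4.4$, whatever the degree, the dimension and the topology of $X$. In degree $0$ this corresponds to the connectedness theorem of Witten and Yau. The result follows from a comparison of distances: if $\Scal_h\geq 0$, then $(M,h)$ embeds in Lee's compactification of $X$ with a bi-Lipschitz constant which is less than $3$ and tends to $1$ as $n\to\infty$. A version at small scales holds for all Poincar\'e-Einstein manifolds. The main tool is a Lipschitz estimate for a Dirichlet problem at infinity, which uses only a lower bound on $\Scal_h$. We give applications to the fundamental group, to the extension of conformal harmonics and to the existence of fillings.
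\end{abstract}

\maketitle

\section{Introduction}

Let $\bar X$ be a compact connected manifold of dimension $n+1\geq 4$, with interior $X$ and non-empty boundary $M$. We call $(X,g)$ a \emph{Poincar\'e-Einstein manifold} with conformal infinity $(M,[h])$, or a \emph{filling} of $(M,[h])$, if $\Ric(g)=-ng$ and if in a collar $(0,\eps)_x\x M$ one has
\begin{equation}\label{model}
g=\frac{dx^2+h_x}{x^2},\qquad h_x|_{x=0}=h .
\end{equation}
Here $h_x$ has the expansion of Fefferman and Graham \cite{FG}: it is smooth in $x$ if $n$ is odd, and may contain powers of $x^n\log x$ if $n$ is even. Each metric of $[h]$ gives such a normal form.

A central problem of the subject is to decide how much of $X$ is determined by $(M,[h])$. For cohomology, this amounts to understanding the connecting map $H^k(M)\to H^{k+1}(\bar X,M)$, that is, to knowing which cycles of $M$ can bound in a filling. Aubry and Guillarmou \cite[Th.~1.3]{AG} gave an analytic meaning to this map. For $n$ even and $k<n/2$ they proved that the sequence
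\begin{equation}\label{ag}
0\longrightarrow H^k(\bar X,M)\longrightarrow Z^k(\bar X)\longrightarrow \mc{H}^k(M)\xrightarrow{\ d_e\ }H^{k+1}(\bar X,M)
\end{equation}
is exact. Here $Z^k(\bar X)$ is the space of closed and coclosed $k$-forms of class $C^{n-2k+1}$ on $\bar X$, the space $\mc{H}^k(M)$ consists of the conformal harmonics of Branson and Gover \cite{BG}, and $d_e\omega_0$ is the image of $[\omega_0]$ by the connecting map. Chen, Kao and Lien \cite{CKL} showed recently that $\mc{H}^k(M)\simeq H^k(M)$ for generic $[h]$. These results do not say when $d_e$ vanishes.\\

In degree $0$ there is a classical answer. Witten and Yau \cite{WY} proved that if $[h]$ contains a metric of positive scalar curvature, then $M$ is connected and $\pi_1(M)\to\pi_1(\bar X)$ is onto. Cai and Galloway \cite{CG} treated zero scalar curvature, and Wang \cite{Wa} gave an approach by harmonic $1$-forms.

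No such vanishing theorem holds in higher degree. The AdS-Schwarzschild fillings of $S^1\x S^{n-1}$ kill the circle and the hyperbolic filling kills the sphere. Moreover Li \cite{Li} found fillings of $S^3$ with unbounded second Betti number and uniformly positive Yamabe constant at infinity. The topological results that we know beyond Witten-Yau require more: a Yamabe constant close to that of the sphere in Li-Qing-Shi \cite{LQS}, or $n=3$ and a large renormalized volume in Chang-Qing-Yang \cite{CQY}.

We show that the Witten-Yau theorem nevertheless extends to all degrees, under its original assumption, in the following form: \emph{a filling can only kill cycles which are small at the scale of the scalar curvature}.

Size is measured by Gromov's filling radius \cite{Gr}. For $M$ connected, the map $K:y\mapsto d_h(y,\cdot)$ embeds $M$ isometrically in $C^0(M)$ with the sup norm. Let $N_r(M)$ be the closed $r$-neighbourhood of $K(M)$. For $M$ disconnected, let $N_r(M)$ be the disjoint union of these sets over the components. The \emph{filling radius} of a homology class of $M$ is the infimum of the $r$ for which its image in $N_r(M)$ vanishes. We set
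\begin{equation}\label{Ln}
L_n:=1+\frac{2}{\sqrt{4n+5}-3},\qquad \rho_n:=\frac{\pi}{2}L_n .
\end{equation}
For $n\geq 3$ one has $L_n<2.79$ and $\rho_n<4.4$, and $L_n\to 1$ as $n\to\infty$.

\begin{theo}\label{th1}
Let $(X^{n+1},g)$ be a Poincar\'e-Einstein manifold with conformal infinity $(M,[h])$, and assume that $\Scal_h\geq n(n-1)$.\\
\textbf{(i)} The embedding $K$ extends to a continuous map $\bar X\to N_{\rho_n}(M)$. In particular, for all $k$ and all coefficients, each class in the kernel of $H_k(M)\to H_k(\bar X)$ has filling radius at most $\rho_n$.\\
\textbf{(ii)} The map $\pi_1(M)\to\pi_1(\bar X)$ is onto, and its kernel is normally generated by loops of length less than $27$. It is thus an isomorphism if the systole of $(M,h)$ is at least $27$.
\end{theo}

Nothing is assumed on the volume of $h$, on the size of its Yamabe constant, or on its Ricci curvature. The round sphere shows that $\rho_n$ cannot be replaced by $\pi/4$.

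Theorem \ref{th1} is a consequence of a metric statement. By Lee \cite{Le}, the choice of $h$ determines a positive solution of $\Delta u=(n+1)u$ with $u=x^{-1}+O(x)$, where $\Delta={\rm Tr}_g\nabla^2$. The metric $\bar g:=u^{-2}g$, used by Qing \cite{Qi}, extends continuously to $\bar X$ and induces $h$ on $M$. We denote its distance by $\bar d$. For $\hh^{n+1}$ and the round metric $h$, the space $(\bar X,\bar g)$ is the unit hemisphere. We prove that the interior never offers a substantial shortcut between points at infinity.

\begin{theo}\label{th2}
Let $(X^{n+1},g)$ be a Poincar\'e-Einstein manifold with conformal infinity $(M,[h])$, and assume that $\Scal_h\geq 0$. Then
\begin{equation}\label{bilip}
\bar d(y,y')\leq d_h(y,y')\leq L_n\,\bar d(y,y')\quad\textrm{ for all }y,y'\in M,
\end{equation}
and the same holds on the boundary of each connected covering of $\bar X$. If $\Scal_h\geq n(n-1)$, then in addition $\bar d(p,M)\leq \pi/2$ for all $p\in\bar X$.
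\end{theo}

We put $d_h=\infty$ between different components, so that \eqref{bilip} contains the theorems of Witten-Yau and Cai-Galloway. When $\Scal_h\geq n(n-1)$, all the compactified fillings of $(M,h)$ are quasi-isometric to $M$, hence to each other, with universal constants. The constant $L_n$ is asymptotically optimal, but it cannot be replaced by $1$ in any dimension; see Section \ref{examples}.

After scaling, any $h$ satisfies $\Scal_h\geq -n(n-1)$, so the next result applies to all Poincar\'e-Einstein manifolds. It bounds the size of a cycle by the depth at which it is killed. This can be viewed as a geometric form of the ultraviolet/infrared relation of Susskind and Witten \cite{SW}.

\begin{theo}\label{th3}
There is a constant $C_n$, depending only on $n$, with the following properties. Let $(X^{n+1},g)$ be a Poincar\'e-Einstein manifold with conformal infinity $(M,[h])$ and $\Scal_h\geq -n(n-1)$.\\
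\textbf{(i)} For all $y,y'\in M$ one has $\min(d_h(y,y'),1)\leq C_n\,\bar d(y,y')$.\\
\textbf{(ii)} If $0<r\leq 1/C_n$, each homology class of $M$ which vanishes in $\bar X_r:=M\cup\{u\geq 1/r\}$ has filling radius at most $C_nr$.
\end{theo}

Let us give three applications. The first one is a criterion, read on the boundary alone, for the vanishing of $d_e$ in \eqref{ag}.

\begin{cor}\label{cor1}
Assume that $n$ is even, $k<n/2$ and $\Scal_h\geq n(n-1)$. Let $\omega_0\in\mc{H}^k(M)$ have zero period on all real homology classes of filling radius at most $\rho_n$. Then, in every filling $X$ of $(M,[h])$, the form $\omega_0$ is the boundary value of an element of $Z^k(\bar X)$.
\end{cor}

The second one concerns the renormalized distance between points $y\neq y'$ of $M$,
\[\ell(y,y'):=\liminf_{p\to y,\ p'\to y'}\big(d_g(p,p')+\log x(p)+\log x(p')\big).\]

\begin{cor}\label{cor2}
If $\Scal_h\geq 0$, then $d_h\leq 2L_ne^{\ell/2}$ in every filling. If $\Scal_h\geq n(n-1)$, then also $d_h\leq L_n\big(\pi+\max(\ell-\log 4,0)\big)$.
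\end{cor}

The third one concerns the existence problem. Fillings exist near the round sphere by Graham-Lee \cite{GL}, and for all classes of positive Yamabe type on $S^3$ by the recent works \cite{MWYZ,Lo}. Gursky and Han \cite{GH} found classes on $S^7$ with no filling on the ball. Our estimate obstructs all topologies at once on certain products, such as $\mathbb{CP}^2\x S^2$.

\begin{cor}\label{cor3}
Let $(N,h_N)$ and $(B,h_B)$ be closed connected manifolds of positive dimension. Assume that $\Scal_{h_N}>0$ and that $N$ is not the boundary of a compact manifold. Then for $\lambda$ large, $(N\x B,[h_N+\lambda^2h_B])$ has no filling.
\end{cor}

We now describe the proof. Given a function $f$ on $M$, we solve $\Delta U=(n+1)U$ with $U\sim f/x$, and we extend $f$ to $\bar X$ by $F=U/u$. The key point (Proposition \ref{lip}) is that
\[|dF|_{\bar g}\leq L_n\sup_M|df|_h\quad\textrm{ if }\Scal_h\geq 0 .\]
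The Bochner formula for $|dF|^2_{\bar g}$ contains the trace-free Hessian of $u$, on which we have no pointwise bound. However, the square of the same tensor appears in Lee's formula for $\Delta(u^2-|du|^2)$, and we use it to build a bounded supersolution which absorbs the bad term.

The superharmonicity of $u^2-|du|^2$ is due to Lee \cite{Le}. Dividing by a supersolution before applying the maximum principle is a standard device, used for instance by Hamilton \cite{Ha}. Theorem \ref{th2} has analogues in other settings, in the boundary causality theorem of Gao and Wald \cite{GW} and in Bamler's concentration of heat kernels along the Ricci flow \cite{Ba}; we do not use them.

The proofs of Theorems \ref{th1}--\ref{th3} need only $\Ric(g)\geq -ng$ and the expansion \eqref{hx} below. We do not determine the best constants in a fixed dimension. Our results also give no information on cycles below the curvature scale, and for instance they do not decide whether the round $\mathbb{RP}^3$ has a filling.

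\section{Poincar\'e-Einstein manifolds and Lee's eigenfunction}

Norms and derivatives are taken with respect to $g$ unless a subscript says otherwise. Our Laplacian $\Delta={\rm Tr}_g\nabla^2$ has the opposite sign to that of \cite{AG}.

\subsection{The Dirichlet problem at infinity}
The first terms of $h_x$ in \eqref{model} are given by (see \cite{FG})
\begin{equation}\label{hx}
h_x=h-x^2A+O(x^3),\qquad A=\frac{\Ric_h-Jh}{n-2},\qquad J={\rm Tr}_hA=\frac{\Scal_h}{2(n-1)} .
\end{equation}
The remainder keeps its order under $x\pl_x$ and under tangential derivatives. Hence, in the collar,
\begin{equation}\label{lap}
\Delta=(x\pl_x)^2-\big(n+x^2J+O(x^3)\big)x\pl_x+x^2\Delta_{h_x}.
\end{equation}
We extend $x$ to a smooth function on $\bar X$ which is positive on $X$.

Let $\hat X$ be the interior of a connected covering of $\bar X$, possibly trivial or infinite, and let $\hat M$ be its boundary. Objects lifted from $\bar X$ keep their names. We write $C_b^\infty(\hat M)$ for the smooth functions which are bounded together with each of their covariant derivatives.

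\begin{lem}\label{poisson}
Let $f\in C_b^\infty(\hat M)$ and $f_2:=(\Delta_hf+Jf)/2n$. There is a smooth solution of $\Delta U=(n+1)U$ on $\hat X$ of the form
\[U=\chi(x)(x^{-1}f+xf_2)+v,\qquad |v|+|dv|\leq Cx^2,\]
where $\chi$ is a cutoff supported in the collar and equal to $1$ near $x=0$.
\end{lem}
\textsl{Proof}: Set $U_0=\chi(x)(x^{-1}f+xf_2)$ and $S=(\Delta-n-1)U_0$. Near $x=0$, formula \eqref{lap} gives $S=x(\Delta_hf+Jf-2nf_2)+O(x^2)$. Thus $|S|\leq Cx^2$ on $\hat X$.

Exhaust $\hat X$ by relatively compact smooth domains $\Omega_j$, and solve $(\Delta-n-1)v_j=-S$ in $\Omega_j$ with $v_j=0$ on $\pl\Omega_j$. The maximum principle gives $|v_j|\leq \sup|S|/(n+1)$. For some $x_0>0$ we have
\[(\Delta-n-1)x^2=(3-3n)x^2+O(x^4)\leq -x^2\quad\textrm{ on }\{x\leq x_0\}.\]
Comparing $\pm v_j$ with a large multiple of $x^2$ on $\Omega_j\cap\{x<x_0\}$, we get $|v_j|\leq Cx^2$ with $C$ independent of $j$. A subsequence converges to a solution $v$ of $(\Delta-n-1)v=-S$ with the same bound. The bound on $dv$ follows from interior elliptic estimates, since $g$ has bounded geometry.
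\qed

\subsection{Lee's compactification}
Let $u$ be the solution on $X$ given by Lemma \ref{poisson} for $f=1$, so that
\begin{equation}\label{uexp}
u=x^{-1}+\frac{J}{2n}x+O(x^2).
\end{equation}
Any solution of $\Delta U=(n+1)U$ on $X$ which tends to $+\infty$ at $M$ is positive, by the strong maximum principle. In particular $\min_X u>0$, and $\bar g=u^{-2}g$ is a continuous Riemannian metric on $\bar X$. We define
\[P:=u^2-|du|^2,\qquad E:=\nabla^2u-ug,\qquad a:=d\log u .\]
The tensor $E$ is trace-free.

\begin{lem}[{\bf Lee}]\label{lee}
The function $P$ extends continuously to $\bar X$, with $P|_M=\Scal_h/n(n-1)$, and it satisfies $\Delta P\leq -2|E|^2$. Consequently $P\geq \min_M\Scal_h/n(n-1)$.
\end{lem}
\textsl{Proof}: Lemma \ref{poisson} gives $u^2=x^{-2}+J/n+O(x)$ and $|du|^2=x^{-2}-J/n+O(x)$, hence the boundary value. Next, $\demi\Delta u^2=(n+1)u^2+|du|^2$, while Bochner's formula gives
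\[\demi\Delta|du|^2=|\nabla^2u|^2+(n+1)|du|^2+\Ric(du,du)\geq |E|^2+(n+1)u^2+|du|^2 .\]
Subtracting yields the differential inequality, and the last claim is the minimum principle.
\qed

\subsection{The distance to the boundary}

\begin{lem}\label{depth}
Let $p\in X$.\\
\textbf{(i)} If $\Scal_h\geq n(n-1)$, then $\bar d(p,M)\leq\pi/2$.\\
\textbf{(ii)} If $\Scal_h\geq -n(n-1)$ and $u(p)\geq 2$, then $\bar d(p,M)\leq 3/u(p)$.
\end{lem}
\textsl{Proof}: By the Laplacian comparison theorem, $\varphi=\cosh d_g(p,\cdot)$ satisfies $\Delta\varphi\leq(n+1)\varphi$ weakly. For $R>0$, let $q$ be a point where $u$ is maximal on the sphere $\{d_g(p,\cdot)=R\}$. The maximum principle gives $u\leq u(q)\varphi/\cosh R$ in the ball, and at $p$ this reads
\[u(q)\geq u(p)\cosh R .\]
Let $c:[0,R]\to X$ be a unit speed geodesic from $p$ to $q$. Its length for $\bar g$ is $\int_0^Rds/u(c(s))$. Since $\bar d(q,M)\to0$ as $R\to\infty$, it suffices to bound this integral.

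In case (i) we have $P\geq 1$, so $u\geq1$ and ${\rm arcosh}\,u$ is $1$-Lipschitz for $g$. As ${\rm arcosh}\,u(q)\geq R$, we get $u(c(s))\geq\cosh s$. The integral is then at most $\pi/2$.

In case (ii) we have $P\geq -1$, so ${\rm arsinh}\,u$ is $1$-Lipschitz. As ${\rm arsinh}\,u(q)\geq\log(2u(q))\geq R+\log u(p)$, we get
\[u(c(s))\geq\sinh\big(s+\log u(p)\big)\geq\tfrac38\,u(p)e^s .\]
The integral is then at most $8/(3u(p))$.
\qed

\section{The Lipschitz estimate}

Let $f\in C_b^\infty(\hat M)$ and let $U$ be given by Lemma \ref{poisson}. We set
\[F:=U/u,\qquad Y:=u\,dF=dU-F\,du ,\]
so that $|Y|=|dF|_{\bar g}$. By Lemma \ref{poisson}, $F$ and $Y$ are bounded on $\hat X$. Near $\hat M$ the lemma gives $F=f+O(x^2)$, as well as
\[dU=-x^{-2}f\,dx+x^{-1}df+O(x),\qquad du=-x^{-2}dx+O(x),\]
where the errors are measured with $g$. Since $|x^{-2}dx|=x^{-1}$, we obtain $Y=x^{-1}df+O(x)$, and therefore
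\begin{equation}\label{bdry}
F=f+O(x^2),\qquad |Y|=|df|_h+O(x),
\end{equation}
uniformly on $\hat M$. We shall work with the operator
\begin{equation}\label{defL}
\mc{L}\psi:=\Delta\psi+2\cjg a,d\psi\cjd=u^{-1}(\Delta-n-1)(u\psi),
\end{equation}
for which $\mc{L}F=0$.

\subsection{A Bochner formula}

\begin{lem}\label{bochner}
Let $V:=u^{-2}P+2u^{-1}|E|$. Then $\demi\mc{L}|Y|^2\geq -V|Y|^2$.
\end{lem}
\textsl{Proof}: Consider the symmetric tensor $T=\nabla^2U-F\nabla^2u$. We have $\nabla_iY_j=T_{ij}-Y_ia_j$, hence
\begin{equation}\label{b1}
\begin{gathered}
|\nabla Y|^2=|T|^2-2T(a,Y)+|a|^2|Y|^2,\\
\cjg a,d|Y|^2\cjd=2T(a,Y)-2\cjg a,Y\cjd^2 .
\end{gathered}
\end{equation}
On $1$-forms, $\Delta$ denotes ${\rm Tr}_g\nabla^2$. Then $\Delta\, dU=(n+1)dU+\Ric(dU)$, and similarly for $u$. Therefore
\[\Delta Y=(n+1)Y+\Ric(Y)-2\nabla^2u(dF)-(\Delta F)\,du .\]
Here $\nabla^2u(dF)=Y+u^{-1}E(Y)$, and $\mc{L}F=0$ gives $(\Delta F)\,du=-2\cjg a,Y\cjd a$. Using $\Ric\geq -ng$, we find
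\begin{equation}\label{b2}
\cjg\Delta Y,Y\cjd\geq -|Y|^2-2u^{-1}E(Y,Y)+2\cjg a,Y\cjd^2 .
\end{equation}
The sum of the three left hand sides in \eqref{b1} and \eqref{b2} is $\demi\mc{L}|Y|^2$. On the right, the terms in $T(a,Y)$ and $\cjg a,Y\cjd^2$ cancel, which leaves
\[\demi\mc{L}|Y|^2\geq |T|^2-(1-|a|^2)|Y|^2-2u^{-1}E(Y,Y).\]
The lemma follows since $1-|a|^2=u^{-2}P$.
\qed

\subsection{A bounded supersolution}
Fix constants $\gamma\geq\demi$ and $\delta>0$ such that $P+\delta>0$ on $X$. Define the smooth positive functions
\[\sigma:=\sqrt{P+\delta},\qquad t:=\frac{\sigma}{u},\qquad w:=\gamma+t,\qquad \theta:=\sqrt{1+\delta u^{-2}} .\]
Note that $t^2+|a|^2=\theta^2$, so $t\leq\theta$, and that $w\geq\gamma$.

\begin{lem}\label{super}
At each point where $\theta\leq 5/4$, the function $Z:=|Y|^2/w^2$ satisfies
\begin{equation}\label{ineqZ}
\mc{L}Z+4\cjg d\log w,dZ\cjd\geq 2\eta Z,\qquad \eta:=\frac{t}{w}\Big(n+1-(\theta+\gamma)(2\theta+\gamma)\Big).
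\end{equation}
\end{lem}
\textsl{Proof}: Put $b=d\log\sigma$, $e=|E|/\sigma$ and $\tau=t/w\in(0,1)$. Lemma \ref{lee} gives $\Delta\sigma\leq-\sigma(e^2+|b|^2)$. By \eqref{defL},
\[\mc{L}t\leq -t\,(e^2+|b|^2+n+1),\qquad dt=t\,(b-a).\]
Consequently
\[\frac{\mc{L}w^2}{2w^2}=\frac{\mc{L}w}{w}+\frac{|dw|^2}{w^2}\leq-\tau(e^2+|b|^2+n+1)+\tau^2|b-a|^2 .\]
Maximizing the quadratic expression in $b$, we have
\[\tau^2|b-a|^2-\tau|b|^2\leq\frac{\tau^2}{1-\tau}|a|^2=\tau\,\frac{t}{\gamma}(\theta^2-t^2).\]
Since $t/\tau=t+\gamma$, we also have
\[V\leq t^2+2te\leq t^2+\frac{t^2}{\tau}+\tau e^2=\tau(t+\gamma)(2t+\gamma)+\tau e^2 .\]
When we add these estimates the terms in $e^2$ cancel, and we obtain
\[\frac{\mc{L}w^2}{2w^2}+V\leq-\tau\big(n+1-q(t)\big),\qquad q(s):=\frac{s}{\gamma}(\theta^2-s^2)+(s+\gamma)(2s+\gamma).\]
The derivative $q'(s)=(\theta^2-3s^2)/\gamma+4s+3\gamma$ is concave in $s$ and positive at $s=0$. Moreover $q'(\theta)\geq 4\theta+\frac32-4\theta^2>0$, because $\gamma\geq\demi$ and $1\leq\theta\leq 5/4$. So $q$ is increasing on $[0,\theta]$, and $q(t)\leq q(\theta)=(\theta+\gamma)(2\theta+\gamma)$. We have shown that
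\[\mc{L}w^2\leq-2(V+\eta)w^2 .\]
Inequality \eqref{ineqZ} now follows from Lemma \ref{bochner} and the identity
\[\mc{L}|Y|^2=w^2\big(\mc{L}Z+4\cjg d\log w,dZ\cjd\big)+Z\,\mc{L}w^2.\]
\qed

\subsection{The case of non-negative scalar curvature}

\begin{prop}\label{lip}
Assume that $\Scal_h\geq0$ and let $f\in C_b^\infty(\hat M)$. Then $F$ is a continuous extension of $f$ to $\hat X\cup\hat M$, and
\[|dF|_{\bar g}\leq L_n\sup_{\hat M}|df|_h\quad\textrm{ on }\hat X .\]
\end{prop}
\textsl{Proof}: Let $\gamma_n=(\sqrt{4n+5}-3)/2$ be the positive root of $(1+\gamma)(2+\gamma)=n+1$. Then $L_n=1+1/\gamma_n$, and $\gamma_n>\demi$ since $n\geq3$. Fix $\gamma\in[\demi,\gamma_n)$.

We have $P\geq0$ by Lemma \ref{lee}, so any $\delta>0$ is allowed. As $\min_Xu>0$, the function $\theta$ tends to $1$ uniformly when $\delta\to0$. For $\delta$ small, \eqref{ineqZ} therefore holds on all of $\hat X$, with $\eta>0$.

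Let $m=\sup|df|_h$, and suppose that $\sup Z>m^2/\gamma^2$. The function $Z$ is smooth and bounded, and $\hat X$ is complete with Ricci curvature bounded below. The Omori-Yau maximum principle \cite{Ya} thus provides points $p_j$ with
\[Z(p_j)\to\sup Z,\qquad |dZ(p_j)|\to0,\qquad \limsup\Delta Z(p_j)\leq0 .\]
By \eqref{bdry} we have $Z\leq m^2/\gamma^2+O(x)$, so the projections of the $p_j$ stay in a compact subset of $X$. The coefficients $a$, $d\log w$ and $\eta$ are lifted from $X$. Along the sequence, the first two are therefore bounded and the third is bounded away from $0$. This contradicts \eqref{ineqZ}.

Hence $|Y|\leq mw/\gamma\leq m(1+\theta/\gamma)$. We conclude by letting $\delta\to0$, and then $\gamma\to\gamma_n$.
\qed

\subsection{The general case}
We now work on $X$ itself. We use the gradient estimate of Cheng and Yau \cite{CY} in the following form. There is a constant $A_n\geq 1$ such that each positive solution of $\Delta\psi=(n+1)\psi$ on a complete $(n+1)$-manifold with $\Ric\geq-ng$ satisfies $|d\log\psi|\leq A_n$.

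\begin{prop}\label{lip2}
Assume that $\Scal_h\geq-n(n-1)$. If $f\in C^\infty(M)$ satisfies $|f|<1$ and $|df|_h\leq2$, then $|dF|_{\bar g}\leq 40A_n$ on $X$.
\end{prop}
\textsl{Proof}: The solutions $u\pm U$ tend to $+\infty$ at $M$, so they are positive. From
\[\frac{2\,dF}{1-F^2}=d\log(u+U)-d\log(u-U)\]
we get $|dF|\leq A_n$. Thus $|Y|\leq10A_n$ on $\{u\leq10\}$.

Since $P\geq-1$, we may take $\delta=2$ and $\gamma=\demi$. On $\{u\geq10\}$ we then have $\theta\leq1.01$ and
\[(\theta+\gamma)(2\theta+\gamma)\leq1.51\cdot2.52<4\leq n+1 .\]
So \eqref{ineqZ} holds there with $\eta>0$, and $Z$ has no positive local maximum in $\{u>10\}$. We have $Z\leq(20A_n)^2$ on $\{u=10\}$, and $\limsup Z\leq 16$ at $M$ by \eqref{bdry}. Hence $Z\leq(20A_n)^2$ on $\{u\geq10\}$. As $w\leq2$ on this set, the proof is complete.
\qed

\section{Proof of the main results}

A path in $\bar X$ can be pushed into the interior with an arbitrarily small change of its $\bar g$-length. Therefore a continuous function on $\bar X$, smooth on $X$ with $|dF|_{\bar g}\leq C$, is $C$-Lipschitz for $\bar d$. The same holds on coverings.\\

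\textsl{Proof of Theorem \ref{th2}}: The inequality $\bar d\leq d_h$ holds because $\bar g$ induces $h$ on the boundary. Let $y,y'\in\hat M$ and $R>0$. The function $f_0=\max(R-d_h(y,\cdot),0)$ is $1$-Lipschitz with compact support. It is thus a uniform limit of smooth compactly supported functions $f_j$ with $\limsup_j\sup|df_j|_h\leq1$. Applying Proposition \ref{lip} to the $f_j$, we get
\[\min(d_h(y,y'),R)=f_0(y)-f_0(y')\leq L_n\,\bar d(y,y').\]
Letting $R\to\infty$ proves \eqref{bilip}, and shows in particular that $\hat M$ is connected. The last assertion is Lemma \ref{depth}(i).
\qed\\

\textsl{Proof of Theorem \ref{th1}}: (i) We know that $M$ is connected. Define $\Phi:\bar X\to C^0(M)$ by McShane's formula
\[\Phi(p)(z):=\min_{y\in M}\big(d_h(y,z)+L_n\bar d(p,y)\big).\]
This map is $L_n$-Lipschitz for $\bar d$. If $p\in M$, then \eqref{bilip} and the triangle inequality show that the minimum is attained at $y=p$, so $\Phi(p)=K(p)$. Every point of $\bar X$ lies within $\pi/2$ of $M$, hence $\Phi(\bar X)\subset N_{\rho_n}(M)$. The map $H_k(M)\to H_k(N_{\rho_n}(M))$ thus factors through $H_k(\bar X)$.

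(ii) Consider the universal covering of $\bar X$. Its boundary $\hat M$ is connected by Theorem \ref{th2}. This means that $\pi_1(M)\to\pi_1(\bar X)$ is onto, with kernel $\pi_1(\hat M)$.

Let $c$ be a smooth loop in $\hat M$, and fill it by a continuous disc in $\hat X\cup\hat M$. Triangulate the disc so finely that adjacent vertices have images at $\bar d$-distance at most $\eps$, and that the boundary edges are arcs of $c$ of length at most $\eps$. Since paths lift to the covering, we can move each interior vertex to a point of $\hat M$ at distance at most $\pi/2$. We leave the boundary vertices in place. By \eqref{bilip}, adjacent vertices are now at $d_h$-distance at most $L_n(\pi+\eps)$.

Send each interior edge to a minimizing geodesic of $\hat M$. This extends $c$ to a map from the $1$-skeleton of the disc to $\hat M$. So $c$ is homotopic in $\hat M$ to a product of conjugates of the boundaries of the triangles. These are loops in $\hat M$ of length at most $3L_n(\pi+\eps)$, which is less than $27$ for $\eps$ small.
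\qed\\

\textsl{Proof of Theorem \ref{th3}}: Set $C'=40A_n$. Applying Proposition \ref{lip2} to smooth approximations of $\min(d_h(y,\cdot),1)-\demi$, we get
\begin{equation}\label{loc}
\min(d_h(y,y'),1)\leq C'\,\bar d(y,y').
\end{equation}
We take $C_n=9C'$, so that (i) holds.

Let $r\leq1/C_n$. By Lemma \ref{depth}(ii), each point of the compact set $\bar X_r$ is within $3r$ of $M$. Cover $\bar X_r$ by finitely many open $\bar d$-balls of radius $4r$ centered at points $y_j\in M$, and let $(\chi_j)$ be a subordinate partition of unity. If two of these balls meet, then \eqref{loc} shows that their centers lie in the same component of $M$, at $d_h$-distance at most $8C'r<1$. Hence
\[\Psi:=\sum_j\chi_j\,K(y_j)\]
is a well defined continuous map $\bar X_r\to N_{8C'r}(M)$. For $y\in M$, inequality \eqref{loc} also gives $\|\Psi(y)-K(y)\|\leq4C'r$. So $\Psi|_M$ is homotopic to $K$ in $N_{8C'r}(M)$ along segments, and (ii) follows.
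\qed\\

\textsl{Proof of Corollary \ref{cor1}}: By Theorem \ref{th1}(i), the class $[\omega_0]$ vanishes on the kernel of $H_k(M;\rr)\to H_k(\bar X;\rr)$. It is therefore the restriction of a class in $H^k(\bar X;\rr)$, and so $d_e\omega_0=0$. We conclude by the exactness of \eqref{ag}.
\qed\\

\textsl{Proof of Corollary \ref{cor2}}: Let $c:[0,D]\to X$ be a minimizing unit speed geodesic from $p$ to $p'$. If $P\geq0$, then $\log u$ is $1$-Lipschitz for $g$, and
\[\bar d(p,p')\leq\int_\rr\min\Big(\frac{e^s}{u(p)},\frac{e^{D-s}}{u(p')}\Big)ds=\frac{2e^{D/2}}{\sqrt{u(p)u(p')}} .\]
If $P\geq1$, set $\alpha={\rm arcosh}\,u(p)$ and $\alpha'={\rm arcosh}\,u(p')$. Then $u(c(s))\geq\cosh(\alpha-s)$ for $s\leq \alpha$, there is a similar bound at the other end, and $u\geq1$ in between. Hence
\[\bar d(p,p')\leq\pi+\max(D-\alpha-\alpha',0).\]
Now let $p\to y$ and $p'\to y'$. Since $xu\to1$ and ${\rm arcosh}\,u=\log(2/x)+o(1)$, both claims follow from \eqref{bilip}.
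\qed\\

\textsl{Proof of Corollary \ref{cor3}}: Let $n=\dim(N\x B)\geq 3$. After a scaling, we may assume that $h=h_N+\lambda^2h_B$ satisfies $\Scal_h\geq n(n-1)$ for $\lambda$ large. Fix an embedding $B\subset\rr^m$. The components of the projection $f:N\x B\to B\subset\rr^m$ have gradients of size $O(1/\lambda)$ for $h$.

Suppose that $X$ is a filling. By Proposition \ref{lip} and Lemma \ref{depth}(i), $f$ extends to a continuous map $\bar X\to\rr^m$ whose image is within $O(1/\lambda)$ of $B$, with a constant independent of $X$. For $\lambda$ large we can compose with the retraction of a tubular neighbourhood of $B$. After smoothing, we get a smooth map $\bar X\to B$ which extends $f$. The preimage of a regular value is a compact manifold with boundary $N$, a contradiction.
\qed

\section{Computations in some special cases}\label{examples}

We finish by testing the constants and the assumptions.

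\subsection{Hyperbolic space}
For $g=dr^2+\sinh^2r\,h$ with $h$ the round metric, we have $u=\cosh r$, and $\bar g$ is the unit hemisphere. So $\bar d=d_h$ on $S^n$, and the bound $\pi/2$ of Theorem \ref{th2} is attained. The fundamental class of $S^n$ vanishes in the ball. By Katz \cite{Ka} its filling radius is $\demi\arccos(-\frac{1}{n+1})>\pi/4$. Thus $\rho_n$ is optimal up to a factor which tends to $2$ as $n\to\infty$.

\subsection{Shortcuts do occur}

\begin{prop}
For each $n\geq3$ there is a Poincar\'e-Einstein metric on the ball $B^{n+1}$, and a metric $h$ with $\Scal_h>0$ in its conformal infinity, such that $\bar d(y,y')<d_h(y,y')$ for some $y,y'\in S^n$.
\end{prop}
\textsl{Proof}: Take $h=ds^2+\phi(s)^2g_{S^{n-1}}$ with $\phi=\sin s+\mu\sin^3s$ on $[0,\pi]$ and $\mu>0$ small. Then $\Scal_h>0$, and $[h]$ has a filling on the ball by \cite{GL}, with the regularity \eqref{model} by \cite{CDLS}. The two poles are at $d_h$-distance $\pi$.

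The sectional curvatures of $h$ in the radial and tangential planes are $k_1=-\phi''/\phi$ and $k_2=(1-\phi'^2)/\phi^2$. Hence $2J=2k_1+(n-2)k_2$ and
\[\kappa:=A(\pl_s,\pl_s)+\frac Jn=k_1+\frac{k_1-k_2}{n}.\]
Consider the curve $x=\eps\phi(s)$ lying above a meridian. By \eqref{hx} and \eqref{uexp}, its $\bar g$-length is
\[\pi+\frac{\eps^2}{2}\int_0^\pi(\phi'^2-\kappa\phi^2)\,ds+O(\eps^3)=\pi-\frac{\eps^2}{2n}\int_0^\pi(2\phi'^2-1)\,ds+O(\eps^3).\]
The last integral is positive, since $\phi'=(1+3\mu\sin^2s)\cos s$. So the length is less than $\pi$ for $\eps$ small.
\qed

\subsection{Negative scalar curvature}
Let $(N,h)$ be a closed connected hyperbolic $n$-manifold. The metric $dr^2+\cosh^2r\,h$ on $\rr\x N$ is Poincar\'e-Einstein, and its conformal infinity consists of two copies of $N$. They are at finite $\bar d$-distance and at infinite $d_h$-distance. So the sign condition in Theorem \ref{th2} and the truncation in Theorem \ref{th3}(i) cannot be removed.

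\end{document}
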